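\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Occupation Time of Critical Branching Random Walk]{On the Occupation Time of a Critical Branching Random Walk in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a critical branching random walk on $\Z^4$ with bounded symmetric steps and an offspring distribution that has an exponential moment. The number $L$ of particles that ever occupy a given finite set is known, in the nearest-neighbor case, to have a tail of the form $\exp\{-\Theta(\sqrt n)\}$. We prove that $\PP\{L\ge n\}\sim Cn^{7/4}e^{-c\sqrt n}$, with explicit $C$ and $c$, and we obtain the corresponding formula for $\PP\{L=n\}$. For a single site and nearest-neighbor steps, $c=\pi\sqrt2/\sigma$, where $\sigma^2$ is the offspring variance. We also prove that, given $L\geq n$, the logarithm of the maximal displacement obeys a central limit theorem, with mean of order $n^{1/2}$ and fluctuations of order $n^{1/4}$.
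\end{abstract}

\maketitle

\section{Introduction}

Dimension four plays for critical branching random walk much the same role that dimension two plays for ordinary random walk. Logarithmic corrections appear there in the size of the range \cite{LGL} and in the probability of hitting a distant point \cite{Zhu}. Given that a distant set is hit, the time spent in it is of logarithmic order and has an exponential limit law; see \cite{LGM} for super-Brownian motion and \cite{CL} for branching random walk.

The upper tail of the occupation time is a different matter. Let $L$ be the number of particles that ever occupy the origin in a critical nearest-neighbor branching random walk on $\Z^d$. Assuming that the offspring distribution has an exponential moment, Angel, Hutchcroft and J\'arai \cite{AHJ} proved that the tail of $L$ is polynomial for $d\le3$ and exponential for $d\ge5$, whereas
\begin{equation}\label{eq:ahj}
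 e^{-C\sqrt n}\le \PP\{L\ge n\}\le e^{-c\sqrt n}\qquad\text{for } d=4 \text{ and large } n.
\end{equation}
Asselah and Schapira \cite{AS} extended these estimates to the time spent in a ball, and raised the question of a limiting constant in the exponent of such bounds. (For two-sided estimates involving two sites, see \cite{Lai}.) The most precise results are those of Berestycki, Hutchcroft and Jego \cite{BHJ} for branching Brownian motion in $\mathbb R^4$. By studying negative solutions of $\Delta v=v^2$ they found the leading term in the logarithm of the tail of the number of \emph{pioneers}, the particles that enter the unit ball before any of their ancestors. For occupation times their results are partial.

Our main objective is to replace \eqref{eq:ahj} by an asymptotic formula for the probability itself. We start with one particle at the origin of $\Z^4$. In each generation, independently,
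\begin{enumerate}
\item[(A)] every particle is replaced by a random number of children, whose distribution has mean $1$, variance $\sigma^2>0$, and a generating function $f$ with radius of convergence greater than $1$;
\item[(B)] every child takes a step according to a symmetric distribution $p$ whose support is finite and generates $\Z^4$.
\end{enumerate}
Fix a finite set $A\subset\Z^4$ with $m\ge1$ points, and from now on let $L$ be the number of particles, in all generations, located in $A$.

Let $\Gamma$ be the covariance matrix of $p$. Throughout we use the norm $|x|^2=x\cdot\Gamma^{-1}x$. By Theorem 4.3.1 of \cite{LL},
\begin{equation}\label{eq:green}
 g(x):=\sum_{k\ge1}p^{*k}(x)=\frac{a}{|x|^2}+O(|x|^{-4}),\qquad a=\frac1{2\pi^2\sqrt{\det\Gamma}}.
\end{equation}
Set $b=\sigma^2a/4$ and $g_A=m^{-1}g*\one_A$, and define
\begin{equation}\label{eq:kappa}
 \kappa=1+\lim_{r\to\infty}\Bigl(\frac2a\sum_{|x|\le r}g_A(x)^2-2\log r\Bigr)
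 +\frac1{bm}\Bigl(\frac12+\sum_{x\in A}g_A(x)\Bigr).
\end{equation}
Finally, define the sequence $(c_k)_{k\ge2}=(1,2,10,72,644,\dots)$ and the number $S$ by
\begin{equation}\label{eq:S}
 c_2=1,\qquad c_k=\frac{k+1}2\sum_{i=2}^{k-1}c_ic_{k+1-i}\quad(k\ge3),\qquad S=\lim_{k\to\infty}\frac{c_k}{(k+3)!}.
\end{equation}

\begin{thm}\label{thm:main}
Under hypotheses {\rm(A)} and {\rm(B)}, the limits in \eqref{eq:kappa} and \eqref{eq:S} exist and are finite, and $S>0$. Put $N=n/(bm)$ and $C_A=4\sqrt\pi\,Se^\kappa/\sigma^2$. Then as $n\to\infty$,
\begin{equation}\label{eq:main}
 \PP\{L=n\}\sim\frac{C_A}{bm}\,N^{5/4}e^{-2\sqrt N}
 \qquad\text{and}\qquad
 \PP\{L\ge n\}\sim C_A\,N^{7/4}e^{-2\sqrt N}.
\end{equation}
\end{thm}

The proof occupies section~\ref{sec:main}. For nearest-neighbor steps $b=2\sigma^2/\pi^2$, and we obtain the following answer to the four-dimensional form of the question of \cite{AS}, for every ball of fixed radius.

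\begin{cor}
For nearest-neighbor steps there is a constant $0<C<\infty$ such that
\[
 \PP\{L\ge n\}\sim Cn^{7/4}\exp\Bigl\{-\frac\pi\sigma\sqrt{\frac{2n}m}\Bigr\}.
\]
\end{cor}

\begin{remark}
The formulas \eqref{eq:main}, constants included, involve the offspring distribution only through its variance. They are unchanged when $A$ is translated, so they hold for every fixed starting point. We do not treat sets or starting points that vary with $n$, or dimensions other than four.
\end{remark}

Our method comes from the work of Lalley and Shao \cite{LS} on the maximal displacement in dimension one. They represent the solution of a nonlinear convolution equation by a discrete Feynman--Kac formula, and show that at its own natural scale the solution is governed by an ordinary differential equation. The difficulty here is that \eqref{eq:main} comes from an exponentially small part of the generating function of $L$, which a scaling limit of that function does not detect. We therefore suppress branching outside a large ball and apply the Feynman--Kac formula to the \emph{derivative with respect to the radius}. By the symmetry of the Feynman--Kac kernel, this derivative is determined by the solution near the boundary of the ball, and there a scaling limit is accurate enough.

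The limiting differential equation is a truncated form of the radial equation studied in \cite{BHJ}, and our kernel is a generating-function version of the killed random walk of \cite{Zhu}. Differentiation in a cutoff is a familiar device from renormalization theory \cite{Pol}. The number $S$ is a Stokes constant; for bounds on such constants by means of coefficient recursions, see for instance \cite{CCK}.

The lower bounds in \cite{AS} and \cite{BHJ} are obtained by forcing the process to travel very far before it returns. Our second theorem shows that this is what actually happens, and says how far the process goes.

\begin{thm}\label{thm:cond}
Let $M$ be the largest value of $|x|$ over all particle locations $x$. Under hypotheses {\rm(A)} and {\rm(B)}, the conditional distribution of
\[
 \frac{2\log M-\sqrt N}{N^{1/4}},
\]
given $L\ge n$, converges as $n\to\infty$ to the normal distribution with mean $0$ and variance $1/2$.
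\end{thm}

This is proved in section~\ref{sec:cond}.

Where do the powers of $N$ come from? The following heuristic is made precise in Proposition~\ref{prop:scale}. Write $s=e^{1/(bmz)}$. If branching is confined to the ball of radius $e^{T/2}$, then $\EE s^L$ becomes singular when $z-2\log z\approx T$. Reaching that radius costs a factor $e^{-T}$. The scale $T$ should therefore contribute about $e^{-T}s^{-n}\approx z^2e^{-z-N/z}$ to $\PP\{L=n\}$. This is largest near $z=\sqrt N$, where $z^2=N$, and the peak has width $N^{1/4}$.

\section{Occupation Time: Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{A Truncated Convolution Equation}

Write
\[
 \br x=\max(|x|,1),\qquad t_x=\log\br x^2,\qquad \|\psi\|_\gamma=\sup_x\br x^\gamma|\psi(x)|.
\]
Comparison with the volume of an ellipsoid gives
\begin{equation}\label{eq:count}
 \#\{x:t_x\le t\}\sim e^{2t}/(4a)\qquad\text{as }t\to\infty.
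\end{equation}
The letters $c,C$ denote positive constants, which may depend on $f$, $p$ and $A$ but never on $T$ or $n$. Let $\chi(u)=\min(\max(u,0),1)$, and put
\[
 \chi_T(x)=\chi(T-t_x),\qquad \Sigma_T=\{x:T-1<t_x<T\}.
\]
We always take $T$ so large that $t_x<T-1$ on $A\cup\{0\}$. Call $T$ \emph{regular} if neither $T$ nor $T-1$ is of the form $t_x$. For such $T$ we have $\partial_T\chi_T=\one_{\Sigma_T}$.

In the \emph{truncated process}, a particle at $x$ reproduces as in (A) with probability $\chi_T(x)$, and otherwise has exactly one child. Its law, started from $x$, is $\PP^x_T$, and $\PP_T=\PP_T^0$. Since the original process has finitely many particles almost surely,
\begin{equation}\label{eq:untrunc}
 \lim_{T\to\infty}\PP_T\{L=n\}=\PP\{L=n\}.
\end{equation}
Define
\begin{gather*}
 F(x)=\EE^x_Ts^L,\qquad v=p*F-1,\\
 h(v)=f(1+v)-1-v=\tfrac12\sigma^2v^2+O(v^3),\qquad H(v)=\int_0^vh.
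\end{gather*}
For $|s|\le1$ we have $|1+v|\le1$. Also $|v|\le m|s-1|g_A$, because $|s^L-1|\le|s-1|L$ and every particle has one child on average. Conditioning on the first generation gives
\[
 F(x)=Q_x(v(x)),\qquad Q_x(v):=s^{\one_A(x)}\bigl(1+v+\chi_T(x)h(v)\bigr).
\]
Convolving with $p$, we obtain the following.

\begin{prop}
For $|s|\le1$ the function $v$ vanishes at infinity and satisfies
\begin{equation}\label{eq:conv}
 v=p*\bigl(v+\chi_Th(v)+(s-1)\one_Af(1+v)\bigr).
\end{equation}
\end{prop}

A harmonic function that vanishes at infinity is zero. So, for functions vanishing at infinity, \eqref{eq:conv} is equivalent to
\begin{equation}\label{eq:int}
 v=g*\bigl(\chi_Th(v)+(s-1)\one_Af(1+v)\bigr).
\end{equation}
We shall need two convolution estimates. Put $G=\delta_0+g$.

\begin{lem}\label{lem:green}
{\rm(i)} If $\sum_x\psi(x)=0$ then $\|G*\psi\|_{5/2}\le C\|\psi\|_{9/2}$.

{\rm(ii)} If $\psi$ has finite support then $\|g*\psi-(g*\psi)(0)\|_{-1/2}\le C\|\psi\|_{3/2}$.
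\end{lem}

\begin{proof}
For (i), write $G*\psi(x)=\sum_w(G(x-w)-G(x))\psi(w)$. When $|w|\le|x|/2$ the difference is $O(\br w\br x^{-3})$ by \eqref{eq:green}. When $|w|>|x|/2$, bound its two terms separately. Each range contributes $O(\br x^{-5/2})\|\psi\|_{9/2}$. For (ii), use $g(x-w)-g(w)=O(\br x\br w^{-3})$ when $|w|>2|x|$, and bound the two terms separately otherwise. Each range contributes $O(\br x^{1/2})\|\psi\|_{3/2}$.
\end{proof}

\subsection{Discrete Feynman--Kac Formulas}

Let $X_j$ be the random walk with step distribution $p$, started at $x$ under $E^x$. Define
\begin{align*}
 q(x)&=Q_x'(v(x))=s^{\one_A(x)}\bigl(1-\chi_T(x)+\chi_T(x)f'(1+v(x))\bigr),\\
 \KK(x,w)&=\sum_{k\ge1}E^x\Bigl[\,\prod_{j=1}^{k-1}q(X_j);\ X_k=w\Bigr].
\end{align*}
Like $F$ and $1+v$, these are power series in $s$ with nonnegative coefficients. Reversing paths shows that $\KK(x,w)=\KK(w,x)$. A dot will denote the derivative in $T$ at fixed $s$.

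\begin{prop}\label{prop:fk}
Each $v(x)$ is locally Lipschitz in $T$, uniformly for $|s|\le1$. For regular $T$ and $|s|<1$,
\begin{equation}\label{eq:fk}
 \dot v(x)=\sum_{w\in\Sigma_T}\KK(x,w)h(v(w)),\qquad
 \partial_sv(x)=\sum_{w\in A}\KK(x,w)f(1+v(w)),
\end{equation}
the second formula being valid for all $T$. Consequently,
\begin{equation}\label{eq:sym}
 \sum_{x\in A}f(1+v(x))\,\dot v(x)=\partial_s\sum_{w\in\Sigma_T}H(v(w)).
\end{equation}
\end{prop}

\begin{proof}
Let $\tilde v$ correspond to a second cutoff $\tilde T$. Then
\[
 \tilde v-v=p*\bigl(\bar q\,(\tilde v-v)+\psi\bigr),\qquad \psi=(\chi_{\tilde T}-\chi_T)h(\tilde v),
\]
where $\bar q(x)$ is the average of $Q_x'$ over the segment from $v(x)$ to $\tilde v(x)$. In particular $|\bar q|\le1$. Iterate this identity. The remainder tends to $0$, since the walk is transient and $\tilde v-v$ vanishes at infinity. Thus
\[
 \tilde v(x)-v(x)=\sum_{k\ge1}E^x\Bigl[\,\prod_{j=1}^{k-1}\bar q(X_j)\,\psi(X_k)\Bigr].
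\]
The sum is dominated by $g*|\psi|(x)$, which gives the Lipschitz property. Dividing by $\tilde T-T$ and using dominated convergence gives the first formula. Varying $s$ instead, with $\psi=(\tilde s-s)\one_Af(1+\tilde v)$, gives the second. By the symmetry of $\KK$, both sides of \eqref{eq:sym} equal $\sum_{x\in A}\sum_{w\in\Sigma_T}f(1+v(x))\KK(x,w)h(v(w))$.
\end{proof}

\subsection{The Radial Equation}

We shall see that $v(x)$ is close to $4\sigma^{-2}|x|^{-2}Y(T-t_x)$, where $Y$ is a complex solution of
\begin{equation}\label{eq:ode}
 Y''+Y'+\chi Y^2=0,\qquad Y(u)=1/Z\ \text{ for }u\le0.
\end{equation}
Write $W=1/Y$. Using the principal logarithm, define
\[
 D_K=\{z\in\mathbb C:\re z>K\text{ or }|\im z|>K\},\qquad \Lambda(z)=z-2\log z.
\]
The map $\Lambda$ is injective on $D_{100}$. Indeed, if $\Lambda(z_1)=\Lambda(z_2)$ then $|\im(z_1-z_2)|\le4\pi$, so the segment $[z_1,z_2]$ lies in $D_{80}$, where $|\Lambda'-1|\le1/40$.

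\begin{lem}\label{lem:inv}
Let $\Psi$ be analytic on $D_K$, with $|\Psi(\xi)-\xi|\le C_0$. Then each $\zeta\in D_{K+C_0+1}$ has exactly one preimage, and it depends analytically on $\zeta$. If such maps $\Psi_T$, with a common $C_0$, converge pointwise to $\xi+\kappa$, then $\Psi_T^{-1}(\zeta)\to\zeta-\kappa$.
\end{lem}

\begin{proof}
Apply Rouch\'e's theorem on the disc of radius $C_0+1$ about $\zeta$. On this disc the convergence of $\Psi_T$ is uniform, by Vitali's theorem.
\end{proof}

\begin{prop}\label{prop:ode}
For some $K_0$ there is a family $Y(u,\xi)$, $u\in\mathbb R$, of solutions of \eqref{eq:ode}, analytic in $\xi\in D_{K_0}$, with the following properties.
\begin{enumerate}
\item[(a)] If $\xi\in D_K$ and $K\ge K_0$, then $W(u,\xi)\in D_{K-C}\subset D_{100}$ for all $u$.
\item[(b)] $|\Lambda(W(u,\xi))-u-\xi|\le C$ for $u\ge0$. As $u\to\infty$, this difference tends to $0$ and $W'\to1$.
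\item[(c)] $|Y(r)|\le(1+|u-r|)|Y(u)|$ for all $r,u$. The function $Y''$ is Lipschitz, and $|Y'|+|Y''|+|Y'''|\le C|Y|^2$ almost everywhere.
\end{enumerate}
Here $C$ does not depend on $K$ or $\xi$.
\end{prop}

\begin{proof}
In terms of $W$ the equation is $W''+W'=\chi+2(W')^2Y$, so
\begin{equation}\label{eq:W}
 W'(u)=\int_0^ue^{r-u}\bigl(\chi(r)+2W'(r)^2Y(r)\bigr)\,dr.
\end{equation}
As long as $|W|\ge100$, a continuity argument gives
\begin{equation}\label{eq:Wcrude}
 |W'|\le5/4,\qquad |W'(u)-1|\le2e^{-u}+1/32.
\end{equation}
On such an interval (c) follows from \eqref{eq:Wcrude} and \eqref{eq:ode}. Inserting (c) in \eqref{eq:W} gives $W'=1+O(e^{-u}+|Y|)$. Insert this in \eqref{eq:W} once more, using $Y(r)=Y(u)+O((1+|u-r|)^2|Y(u)|^2)$, to get $W'=1+2Y+O(e^{-u/2}+|Y|^2)$. Therefore, as long as $W\in D_{100}$,
\begin{equation}\label{eq:Lam}
 \frac d{du}\Lambda(W)=W'(1-2Y)=1+O(e^{-u/2}+|Y|^2).
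\end{equation}
By \eqref{eq:Wcrude}, $\re W'\ge1/2$ for $u\ge2$. Since $|W|\ge\max(100,|\re W|)$, the integral of $|Y|^2$ is at most an absolute constant. Hence $\Lambda(W(u))=\Lambda(Z)+u+O(1)$, and so $|\im W-\im Z|\le C$. Also $\re W\ge\re Z-3$. Thus if $Z\in D_K$ with $K$ large, the solution remains in $D_{K-C}$ forever.

For such $Z$ we have $W\to\infty$ and $W'\to1$. By \eqref{eq:Lam}, the limit $\xi=\lim_{u\to\infty}(\Lambda(W(u))-u)$ exists, is analytic in $Z$, and equals $\Lambda(Z)+O(1)$. Substitute $Z=\xi'+2\log\xi'$. Then $\xi=\xi'+O(1)$, and $Z\in D_{K-2\pi}$ when $\xi'\in D_K$. Lemma~\ref{lem:inv} now lets us take $\xi$ as the parameter.
\end{proof}

By (b), $|Y(u,\xi)|\le C/|\xi|$ for $u\le1$. Define
\begin{equation}\label{eq:B}
 B(\xi)=\frac13\int_0^1e^uY(u,\xi)^3\,du,\qquad
 S_*=-\frac1{2\pi i}\int_{K-i\infty}^{K+i\infty}e^\xi B'(\xi)\,d\xi.
\end{equation}
Cauchy's estimate gives $|B'(\xi)|\le C|\xi|^{-3}$ on $D_{K_0+1}$, so the last integral converges absolutely and does not depend on $K>K_0+1$.

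\begin{lem}\label{lem:stokes}
$\lim_{k\to\infty}c_k/(k+3)!=S_*$, and $S_*>0$.
\end{lem}

We postpone the proof to section~\ref{ssec:stokes}.

\subsection{Scaling Limits}

We now correct the radial solutions so that they solve \eqref{eq:conv} exactly.

\begin{prop}\label{prop:limit}
For some $K_1\geq100$ and all large $T$ there are functions $\hat v_T(\cdot,\zeta)$ on $\Z^4$, analytic in $\zeta\in D_{K_1}$, with the following properties.
\begin{enumerate}
\item[(a)] If $\zeta\in D_K$ and $K\ge K_1$, then $\|\hat v_T\|_2\le C/K$, with $C$ independent of $K$.
\item[(b)] If both $z$ and $\zeta=\Lambda(z)-T$ lie in $D_{K_1}$, then $\hat v_T(\cdot,\zeta)$ solves \eqref{eq:conv} with $s=e^{1/(bmz)}$, and $\|\hat v_T\|_{3/2}\le C/|z|$.
\item[(c)] $|\hat v_T|\le Ce^{-T}/|\zeta|$ on $\Sigma_T$, and for fixed $\zeta$,
\[
 \lim_{T\to\infty}\ \sup_{x\in\Sigma_T}\bigl|e^{t_x}\hat v_T(x,\zeta)-4\sigma^{-2}Y(T-t_x,\zeta-\kappa)\bigr|=0.
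\]
\end{enumerate}
\end{prop}

\begin{proof}
Take $\xi\in D_K$ with $K$ large, and put
\[
 y(t)=Y(T-t,\xi),\qquad \varepsilon=y(0),\qquad V(x)=b^{-1}g_A(x)y(t_x),\qquad \nu=\one_A/m.
\]
Then $y''-y'+\chi(T-t)y^2=0$. By Proposition~\ref{prop:ode}, $|y|\le C/K$, and $|y(t)|\le(1+t)|\varepsilon|$ for $t\ge0$.

\emph{Step 1: the defect of $V$.} Let $\rho=p*(V+\chi_Th(V)+b^{-1}\varepsilon\nu)-V$. Since $g_A-p*g_A=p*\nu$,
\begin{equation}\label{eq:rho}
 b\rho=(p-\delta_0)*\bigl(g_A\,(y(t_\cdot)-\varepsilon)\bigr)+b\,p*(\chi_Th(V)).
\end{equation}
On any bounded set this is $O(|\varepsilon|^2)$. For large $x$ the function $g_A$ is harmonic at $x$, so the first term equals
\[
 \sum_wp(w)\,g_A(x+w)\bigl(y(t_{x+w})-y(t_x)\bigr).
\]
We compute up to errors $O(|y(t_x)|^2|x|^{-5})$, using Proposition~\ref{prop:ode}(c). By \eqref{eq:green}, we may replace $g_A$ by the smooth function $am^{-1}\sum_{x'\in A}|\cdot-x'|^{-2}$. The $j$th derivatives of this function differ from those of $a|\cdot|^{-2}$ by $O(|x|^{-3-j})$. Now expand in $w$ to second order. The linear term vanishes by symmetry, and the quadratic term gives one half of the Laplacian in the coordinates $\Gamma^{-1/2}x$. In $\mathbb R^4$,
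\[
 \tfrac12\Delta\bigl(r^{-2}\phi(\log r^2)\bigr)=2r^{-4}(\phi''-\phi').
\]
So the first term of \eqref{eq:rho} is $-2a|x|^{-4}\chi_T(x)y(t_x)^2$ to this accuracy. The second term is its negative to the same accuracy, because $\sigma^2a^2/(2b)=2a$. Hence
\begin{equation}\label{eq:rhobound}
 \|\rho\|_{9/2}\le C|\varepsilon|^2.
\end{equation}

\emph{Step 2: the total defect.} Let $T\to\infty$ with $\xi$ fixed. Then $\varepsilon\to0$, and $W'\to1$ gives $y(t)=\varepsilon+\varepsilon^2t+o(|\varepsilon|^2)$ for each $t$. By \eqref{eq:rho}, \eqref{eq:rhobound} and dominated convergence,
\[
 b\varepsilon^{-2}\sum_x\rho(x)\longrightarrow\sum_x\rho_0(x),\qquad
 \rho_0=(p-\delta_0)*(g_At_\cdot)+\frac2a\,p*g_A^2.
\]
For any $\phi$, the sum of $(p-\delta_0)*\phi$ over $|x|\le r$ involves only the $O(r^3)$ sites within a bounded distance of the sphere $|x|=r$. At these sites $g_A^2=O(r^{-4})$ and
\[
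 g_A(x)t_x=2g_A(x)\log r+ar^{-4}(|x|^2-r^2)+O(r^{-4}).
\]
Since $(p-\delta_0)*g_A=-p*\nu$ and $(p-\delta_0)*|\cdot|^2=4$, it follows from \eqref{eq:count} that
\begin{equation}\label{eq:rho0}
 \sum_{|x|\le r}\rho_0(x)=-2\log r+1+\frac2a\sum_{|x|\le r}g_A(x)^2+o(1).
\end{equation}
In particular, the limit in \eqref{eq:kappa} exists.

\emph{Step 3: correction.} Given $\eta$ with $\|\eta\|_{5/2}\le|\varepsilon|$, set $\hat v=V+\eta$ and
\begin{gather*}
 \psi_1=\rho+p*\bigl(\chi_T(h(\hat v)-h(V))\bigr),\qquad \theta=b^{-1}\varepsilon-\sum_x\psi_1(x),\\
 s=1+\frac{\theta}{\sum_{x\in A}f(1+\hat v(x))},\qquad
 \psi=\psi_1+p*\bigl((s-1)\one_Af(1+\hat v)-b^{-1}\varepsilon\nu\bigr).
\end{gather*}
Then $\sum\psi=0$. Since $\|\hat v\|_2\le C/K$ and $|\theta|\le C|\varepsilon|$, the map $\eta\mapsto\psi$ has Lipschitz constant $C/K$ from $\|\cdot\|_{5/2}$ to $\|\cdot\|_{9/2}$. At $\eta=0$ we have $\|\psi\|_{9/2}\le C|\varepsilon|^2$. By Lemma~\ref{lem:green}(i), for large $K$ the map $\eta\mapsto G*\psi$ is a contraction of the ball $\|\eta\|_{5/2}\le|\varepsilon|$. Its fixed point satisfies $\|\eta\|_{5/2}\le C|\varepsilon|^2$, and is analytic in $\xi$ as a uniform limit of iterates. The identity $\eta-p*\eta=\psi$ says exactly that $\hat v$ solves \eqref{eq:conv} with the above value of $s$. Moreover $\|\hat v\|_2\le C/K$ and $\|\hat v\|_{3/2}\le C|\varepsilon|$.

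\emph{Step 4: change of parameter.} We have $|h(\hat v(x))-h(V(x))|\le C|\varepsilon|^3(1+t_x)\br x^{-9/2}$, so $b\theta=\varepsilon-b\sum\rho+O(|\varepsilon|^3)$. On $A$ we have $f(1+\hat v)=1+b^{-1}\varepsilon g_A+O(|\varepsilon|^2)$. Expanding the logarithm,
\[
 z_T(\xi):=\frac1{bm\log s}=\frac1\varepsilon+\frac b{\varepsilon^2}\sum_x\rho(x)+\frac1{bm}\Bigl(\frac12+\sum_{x\in A}g_A(x)\Bigr)+O(|\varepsilon|).
\]
Thus $z_T(\xi)-W(T,\xi)$ is uniformly bounded, and by \eqref{eq:rho0} it tends to $\kappa$ as $T\to\infty$. In particular $z_T(\xi)\in D_{100}$ if $K$ is large. By Proposition~\ref{prop:ode}(b), Lemma~\ref{lem:inv} applies to $\Psi_T(\xi)=\Lambda(z_T(\xi))-T$.

Let $\hat v_T(\cdot,\zeta)$ be the solution $\hat v$ with parameter $\xi=\Psi_T^{-1}(\zeta)$. Then (a) holds, and (b) follows from the injectivity of $\Lambda$. Finally, $|\varepsilon|\le(1+T)|Y(0,\xi)|\le CT/|\zeta|$ and $a/b=4/\sigma^2$, so on $\Sigma_T$,
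\[
 e^{t_x}\hat v_T(x,\zeta)=4\sigma^{-2}Y(T-t_x,\Psi_T^{-1}(\zeta))+O(Te^{-T/4}/|\zeta|).
\]
Since $\Psi_T^{-1}(\zeta)\to\zeta-\kappa$, this proves (c).
\end{proof}

\begin{cor}\label{cor:BT}
Let $B_T(\zeta)=e^T\sum_{x\in\Sigma_T}H(\hat v_T(x,\zeta))$. For $\zeta\in D_{K_1+1}$,
\[
 |B_T'(\zeta)|\le C|\zeta|^{-3}\qquad\text{and}\qquad\lim_{T\to\infty}B_T'(\zeta)=\frac4{b\sigma^2}B'(\zeta-\kappa).
\]
\end{cor}

\begin{proof}
Since $H(v)=\sigma^2v^3/6+O(v^4)$, Proposition~\ref{prop:limit}(c) and \eqref{eq:count} give $|B_T(\zeta)|\le C|\zeta|^{-3}$ and
\[
 B_T(\zeta)\to\frac{\sigma^2}6\Bigl(\frac4{\sigma^2}\Bigr)^3\frac1{2a}\int_0^1e^uY(u,\zeta-\kappa)^3\,du=\frac4{b\sigma^2}B(\zeta-\kappa).
\]
Now apply Cauchy's formula on discs of radius $1$.
\end{proof}

\subsection{The Contribution of a Single Scale}

Fix a large constant $K\ge K_1+2$; constants may now depend on it. Define $z_0=z_0(T)>2$ and $\lambda=\lambda(T)$ by
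\[
 \Lambda(z_0)=T+K,\qquad \lambda=\frac1{bmz_0}.
\]
Then $z_0=T+O(\log T)$, and
\begin{equation}\label{eq:weight}
 e^{-T-K-n\lambda}=z_0^2\,e^{-z_0-N/z_0}.
\end{equation}
From now on $s$, $z$ and $\zeta$ are related by $z=1/(bm\log s)$ and $\zeta=\Lambda(z)-T$. Fix $0<\delta<1$ with $1/(2bm\delta)\ge2(K+7)$. As in the circle method, we split the circle $|s|=e^\lambda$ into a \emph{major arc} $|\arg s|\le\delta$ and a \emph{minor arc} $|\arg s|\ge\delta$.

On the major arc, $z$ lies on the circle with diameter $[0,z_0]$. We parametrize it by signed arc length $\ell$:
\begin{equation}\label{eq:arc}
 z=\tfrac12z_0\bigl(1+e^{2i\ell/z_0}\bigr),\qquad \log s=\lambda\bigl(1-i\tan(\ell/z_0)\bigr).
\end{equation}

\begin{lem}\label{lem:arc}
For large $T$, on the major arc, $z$ and $\zeta$ lie in $D_{K-1}$, $|\zeta|\ge c(1+|\ell|)$, and $|d\zeta/d\ell|\le2$. As $T\to\infty$, $\zeta\to K+i\ell$ and $d\zeta/d\ell\to i$, uniformly for bounded $\ell$.
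\end{lem}

\begin{proof}
Once $\lambda\le\delta$ we have $2(K+7)\le|z|\le z_0$. Considering separately $|z-z_0|\le z_0/2$ and $|z-z_0|>z_0/2$, we get
\[
 \zeta=K+z-z_0-2\log(z/z_0)=K+(1+o(1))(z-z_0)
\]
uniformly on the arc. Together with $d\zeta/dz=1-2/z$, this gives the limits and the derivative bound. It also gives $z,\zeta\in D_{K-1}$ when $|z-z_0|\le2(K+7)$. Elsewhere on the arc,
\[
 |\im z|=|z|\,|z-z_0|/z_0\ge\tfrac12\min(|z|,|z-z_0|)\ge K+7,
\]
and so $|\im\zeta|>K$. The lower bound on $|\zeta|$ follows because $|z-z_0|\ge2|\ell|/\pi$.
\end{proof}

\begin{lem}\label{lem:cont}
For large $T$, the power series $v(x)$ has radius of convergence greater than $e^\lambda$, and $v(x)=\hat v_T(x,\zeta)$ near the major arc. The series $F(x)$, $q(x)$ and $\KK(x,w)$ converge absolutely for $|s|\le e^\lambda$.
\end{lem}

\begin{proof}
Fix $T$. Equation \eqref{eq:int} is a finite analytic system for the values of $v$ on $\{t_x<T\}$, and these determine all other values. At $(s,v)=(1,0)$ its right side vanishes, as does its derivative in $v$. By the implicit function theorem it has a unique small solution for $s$ near $1$, analytic in $s$. This solution agrees with $v$ for $|s|\le1$. It also agrees with $\hat v_T$ for real $s>1$ near $1$, because $\zeta\to+\infty$ as $s\downarrow1$, and then $\hat v_T\to0$ by Proposition~\ref{prop:limit}(a).

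Proposition~\ref{prop:limit}(b) applies on all of $(1,e^\lambda]$. So $1+v(x)$ continues analytically along $[0,e^\lambda]$. Its coefficients are nonnegative, and Pringsheim's theorem gives the claim about the radius. Agreement with $\hat v_T$ propagates along the major arc by Lemma~\ref{lem:arc}.

At $s=e^\lambda$ the function $v$ is small, so $F$ and $q$ are finite. There $q\ge1$ and $f(1+v)\ge1$. The second identity in \eqref{eq:fk} is an identity of series with nonnegative coefficients. From it, and by concatenating paths, we get at $s=e^\lambda$
\begin{equation}\label{eq:Kbound}
 p^{*j}(w'-w)\,\KK(x,w)\le\KK(x,w')\le\partial_sv(x)\qquad(w'\in A,\ j\ge0).
\end{equation}
Irreducibility of the walk finishes the proof.
\end{proof}

For regular $T$, formula \eqref{eq:fk} now extends $\dot v$, and with it $\dot F(0)=q(0)\dot v(0)$, to the disc $|s|\le e^\lambda$. Identity \eqref{eq:sym} persists there.

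\begin{lem}\label{lem:arcs}
For large regular $T$, uniformly on the major arc,
\begin{equation}\label{eq:major}
 \dot F(0)=\frac{e^{-T}}m\bigl(1+O(1/|z|)\bigr)B_T'(\zeta)\frac{d\zeta}{ds}+O(e^{-5T/4}).
\end{equation}
On the minor arc, $|\dot F(0)|\le Ce^{-T}T^{-2}$.
\end{lem}

\begin{proof}
Differentiating \eqref{eq:int} in $T$, and continuing in $s$, gives
\[
 \dot v=g*\bigl((q-1)\dot v+\one_{\Sigma_T}h(v)\bigr),
\]
where the function in parentheses has finite support. On the major arc, Proposition~\ref{prop:limit} shows that $\|q-1\|_2$ is as small as we please if $K$ is large. It also gives $\|q-1\|_{3/2}\le C/|z|$ and $\|\one_{\Sigma_T}h(v)\|_{3/2}\le Ce^{-5T/4}$. By Lemma~\ref{lem:green}(ii), the finite number $I=\|\dot v-\dot v(0)\|_{-1/2}$ therefore satisfies
\[
 I\le\tfrac12I+C|\dot v(0)|/|z|+Ce^{-5T/4},
\]
with $C$ independent of $K$. Hence the left side of \eqref{eq:sym} is
\[
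 m\dot v(0)\bigl(1+O(1/|z|)\bigr)+O(e^{-5T/4}).
\]
The right side is $e^{-T}B_T'(\zeta)\,d\zeta/ds$. Since $|z|>K-1$ is large and $q(0)=1+O(1/|z|)$, this proves \eqref{eq:major}.

For the minor arc, we first show that from any starting point two consecutive values of $L$ have probabilities bounded below, uniformly in large $T$. Choose a possible family size $k\ge2$, a possible step $w\ne0$, and a point $x'\in A$ maximizing $x'\cdot w$. There is a finite realization of positive probability with a childless particle at $x'$. Give this particle $k$ children at $x'+w$. Give one of those $k$ children of its own, one at $x'$ and the rest at $x'+2w$, and leave all other new particles childless. This raises $L$ by exactly $1$.

At $s=e^\lambda$ we have $F=1+O(1/T)$ on $A$. The two consecutive terms cancel by a fixed amount when $|\arg s|\ge\delta$, so on the minor arc $|F|\le1-c$ on $A$. For any $x$, the value $F(x)$ is the expected product of the values of $F$ at the particles that are the first in their line of descent to lie in $A$. Hence $|F|\le1$ everywhere, and
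\[
 c\,\PP^x_T\{L\ge1\}\le\re(1-F(x))\le|1-F(x)|\le2\,\PP^x_T\{L\ge1\}.
\]
Averaging over one step, we see that the values of $|v(x)|$ at any two points of the minor arc are comparable. At the endpoint $s=e^{\lambda+i\delta}$ the number $z$ is bounded, so $|\zeta|\ge T/2$. By Proposition~\ref{prop:limit}(c), it follows that $|v|\le Ce^{-T}/T$ on $\Sigma_T$ along the whole minor arc.

Furthermore $|q|\le e^{\lambda\one_A}$, because $|1+v|\le1$. The number $\mathcal V$ of visits of the walk to $A\cup\{0\}$ has an exponential tail, by transience, and from $w\in\Sigma_T$ this set is hit with probability $O(e^{-T})$. Thus $|\KK(w,0)|\le E^w[\mathcal Ve^{\lambda\mathcal V}]\le Ce^{-T}$ for large $T$. Now \eqref{eq:fk} gives $|\dot F(0)|\le Ce^{2T}e^{-T}(e^{-T}/T)^2$.
\end{proof}

\begin{prop}\label{prop:scale}
There is $T_0$ such that for regular $T\ge T_0$ and all $n$,
\[
 \partial_T\PP_T\{L=n\}=z_0^2\,e^{-z_0-N/z_0}R(n,T),
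\]
where $R$ is bounded. If $T\to\infty$ and $N/z_0^2\to1$, then $R(n,T)\to4S_*e^\kappa/(bm\sigma^2)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:fk} we may differentiate Cauchy's coefficient formula on $|s|=1/2$. Enlarging the circle,
\[
 \partial_T\PP_T\{L=n\}=\frac1{2\pi i}\oint_{|s|=e^\lambda}s^{-n-1}\dot F(0)\,ds.
\]
The minor arc and the last term of \eqref{eq:major} contribute $O(T^{-2}e^{-T-n\lambda})$. Counterclockwise motion of $s$ decreases $\ell$, so what remains is
\[
 -\frac{e^{-T-n\lambda}}{2\pi im}\int e^{i(N/z_0)\tan(\ell/z_0)}\bigl(1+O(1/|z|)\bigr)B_T'(\zeta)\frac{d\zeta}{d\ell}\,d\ell.
\]
By Corollary~\ref{cor:BT} and Lemma~\ref{lem:arc}, the integrand is bounded by $C(1+|\ell|)^{-3}$. In the stated limit the integral therefore converges to
\[
 \frac4{b\sigma^2}\int_{K-i\infty}^{K+i\infty}e^{\zeta-K}B'(\zeta-\kappa)\,d\zeta=-2\pi i\,\frac{4S_*e^{\kappa-K}}{b\sigma^2}.
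\]
The proposition follows from \eqref{eq:weight}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The function $T\mapsto\PP_T\{L=n\}$ is locally Lipschitz, so by \eqref{eq:untrunc},
\[
 \PP\{L=n\}=\PP_{T_0}\{L=n\}+\int_{T_0}^\infty z_0^2\,e^{-z_0-N/z_0}R(n,T)\,dT.
\]
The first term is exponentially small in $n$, by Lemma~\ref{lem:cont}. In the integral, $dT=(1-2/z_0)\,dz_0$. Substitute $z_0=\sqrt N+\gamma N^{1/4}$, so that
\[
 z_0+\frac N{z_0}=2\sqrt N+\frac{\gamma^2}{1+\gamma N^{-1/4}}.
\]
After division by $N^{5/4}e^{-2\sqrt N}$, the integrand in $\gamma$ is at most $C(1+|\gamma|)^2e^{-\gamma^2/(1+|\gamma|)}$ in absolute value. By Proposition~\ref{prop:scale} and Lemma~\ref{lem:stokes}, it converges almost everywhere to $4Se^\kappa e^{-\gamma^2}/(bm\sigma^2)$. Dominated convergence gives the first formula in \eqref{eq:main}. The second follows by summation, since $\int_N^\infty t^{5/4}e^{-2\sqrt t}\,dt\sim N^{7/4}e^{-2\sqrt N}$. \qed

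\medskip
Stopping the integral at a finite point gives the following.

\begin{cor}\label{cor:partial}
If $(T_n-\sqrt N)/N^{1/4}\to\gamma\in\mathbb R$, then
\[
 \frac{\PP_{T_n}\{L=n\}}{\PP\{L=n\}}\longrightarrow\Phi(\gamma):=\frac1{\sqrt\pi}\int_{-\infty}^\gamma e^{-t^2}\,dt.
\]
\end{cor}

\subsection{Proof of Lemma~\ref{lem:stokes}}\label{ssec:stokes}

Consider \eqref{eq:ode} with $\omega=1/Z$ near $0$. For bounded $u\ge0$ the solution is analytic in $\omega$, and $Y=\omega+O(\omega^2)$. So we can write $-Y'=\beta(u,Y)$, with a convergent series $\beta(u,y)=\sum_{k\ge2}\beta_k(u)y^k$. The differential equation becomes $\partial_u\beta+\beta=\chi y^2+\beta\,\partial_y\beta$, that is,
\[
 \beta_2'+\beta_2=\chi,\qquad \beta_k'+\beta_k=\frac{k+1}2\sum_{i=2}^{k-1}\beta_i\beta_{k+1-i}\quad(k\ge3).
\]
By induction, $\beta_k(u)\to c_k$ as $u\to\infty$.

We next derive the analogue of \eqref{eq:sym}. Write $Y_\omega=\partial_\omega Y$. Differentiating $-Y'=\beta(u,Y)$ in $u$ and in $\omega$ gives
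\[
 J:=Y'Y_\omega'-Y''Y_\omega=(\partial_u\beta)(u,Y)\,Y_\omega.
\]
By \eqref{eq:ode}, $J(0)=0$ and $J'=-J+\chi'Y^2Y_\omega$. So $J=e^{-u}\partial_\omega B$ for $u\ge1$, where $B=\frac13\int_0^1e^rY(r)^3\,dr$ is viewed as a function of the initial value. Cauchy's formula, with the changes of variable from $y$ to $\omega$ to $Z$, gives
\begin{equation}\label{eq:betak}
 \beta_k'(u)=-\frac{e^{-u}}{2\pi i}\oint W(u)^{k+1}\,dB,
\end{equation}
where $Z$ runs counterclockwise around a large circle.

By the proof of Proposition~\ref{prop:ode} and by \eqref{eq:Wcrude}, the integrand is analytic on $D_C\cup\{\re Z<-5u/4-100\}$, which is the complement of a rectangle. Fix a large $K'$, and let $\mathcal H$ be the boundary of $D_{K'}$, oriented from the lower half-plane to the upper. For large $u$, deform the circle into the image under $\xi\mapsto Z=W(0,\xi)$ of $\mathcal H\cap\{\re\xi\ge-3u/2\}$, closed by a straight segment. Since $Z=\xi+O(\log|\xi|)$, this segment has length $O(\log u)$, and on it $Z=-3u/2+O(\log u)$. In particular it passes to the left of the rectangle.

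Let $z_u>u$ solve $\Lambda(z_u)=u$. On the segment, $|W(u)|\le u$ by \eqref{eq:Wcrude}, and $|dB/dZ|\le Cu^{-4}$. So the segment contributes $o(1)z_u^{k+1}$ to the integral as $u\to\infty$, uniformly in $k$. On the rest of the contour, Proposition~\ref{prop:ode}(b) gives
\[
 |\im W(u)|\le C,\qquad -u/2-C\le\re W(u)-2\log|W(u)|\le u+C.
\]
Hence $|W(u)|\le z_u+C$. For fixed $\xi$ it also gives $W(u,\xi)-z_u\to\xi$, so that $(W/z_u)^{k+1}\to e^\xi$ if $k/z_u\to1$. Since $|B'(\xi)|\le C|\xi|^{-3}$, the vertical line in \eqref{eq:B} may be deformed into $\mathcal H$, and dominated convergence applies in \eqref{eq:betak}. We conclude that for some $u_0$,
\begin{align*}
 |\beta_k'(u)|&\le Ce^{-u}(z_u+C)^{k+1}&&\text{for all $k$ and all $u\ge u_0$},\\
 \beta_k'(u)&=(S_*+o(1))\,e^{-u}z_u^{k+1}&&\text{as $k\to\infty$ with $z_u/k\to1$}.
\end{align*}
Now $c_k=\beta_k(u_0)+\int_{u_0}^\infty\beta_k'(u)\,du$, and $|\beta_k(u_0)|\le C^k$. With $z=z_u$ we have $e^{-u}du=z^2e^{-z}(1-2/z)\,dz$. The gamma density $z^{k+3}e^{-z}/(k+3)!$, and its translate by $C$, concentrate where $z/k$ is near $1$. Therefore $c_k/(k+3)!\to S_*$.

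Finally, for $k\ge6$ the terms $i=2,3,k-2,k-1$ of \eqref{eq:S} give $c_k\ge(k+1)(c_{k-1}+2c_{k-2})$. For $r_k=c_k/(k+3)!$ this implies
\[
 r_k\ge\Bigl(1-\frac2{(k+2)(k+3)}\Bigr)\min_{2\le j<k}r_j.
\]
The infinite product of these factors is positive, so $S_*>0$. \qed

\section{Conditional Limit Theorem}\label{sec:cond}

\subsection{Particles that leave a ball}

Corollary~\ref{cor:partial} concerns a process that stops branching outside a ball, while Theorem~\ref{thm:cond} concerns one that stays inside it. To compare the two, fix a level $T'$. Let $L^\circ$ count the particles in $A$ whose ancestral line stays in $\{t_x\le T'\}$. Let $\mathcal N$ count the particles that are the first in their line of descent to leave this set.

\begin{lem}\label{lem:exit}
For large $T$, for $T'\ge T-1$, and for $s=e^{\lambda(T)}$,
\[
 \EE_T[\mathcal Ns^L]\le CT^2\qquad\text{and}\qquad\EE_T[(L-L^\circ)s^L]\le CT^4e^{-T'}.
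\]
\end{lem}

\begin{proof}
Proposition~\ref{prop:limit}(a), Cauchy's estimate in $\zeta$, and $|d\zeta/ds|\le CT^2$ give $\|\partial_sv\|_2\le CT^2$. By \eqref{eq:Kbound},
\begin{equation}\label{eq:KT}
 \KK(x,w)\le CT^2\br x^{-2}\qquad\text{for }w\in A\cup\{0\}.
\end{equation}
Let $\tau$ be the exit time of the walk from $\{t_x\le T'\}$, and put $\Pi=\prod_{j=1}^\tau q(X_j)$. Since $q\ge1$, the strong Markov property gives $\KK(0,x)\ge E^0[\Pi\,g(x-X_\tau)]$. Letting $x\to\infty$ and using \eqref{eq:green} and \eqref{eq:KT}, we get $E^0\Pi\le CT^2$.

Condition successively on the generations. This shows that the expectation of $s^L$ times the number of particles with ancestral path $x_0=0,x_1,\dots,x_k$ is
\[
 F(x_k)\prod_{j=0}^{k-1}p(x_{j+1}-x_j)\,q(x_j).
\]
Both $F$ and $q$ lie between $1$ and $C$. Summing over paths gives $\EE_T[\mathcal Ns^L]\le CE^0\Pi$, and
\[
 \EE_T[(L-L^\circ)s^L]\le CE^0\Bigl[\Pi\sum_{w\in A}\KK(X_\tau,w)\Bigr]\le CT^4e^{-T'}.\qedhere
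\]
\end{proof}

\begin{lem}\label{lem:convex}
If $\varphi\ge0$ is convex and nondecreasing, then $\EE_T\varphi(L^\circ)\le\EE\varphi(L^\circ)$.
\end{lem}

\begin{proof}
By monotone convergence it suffices to count only the first $k$ generations. We use induction on $k$, for all $\varphi$ and all starting points $x$ at once. Outside the ball both counts vanish. Inside, the count is $\one_A(x)$ plus a random sum of i.i.d.\ nonnegative contributions $L_i$ from the children. By the induction hypothesis, replacing these one at a time by their untruncated versions cannot decrease the expectation. Next, $j\mapsto \EE\varphi(\one_A(x)+L_1+\dots+L_j)$ is convex. By Jensen's inequality, replacing a single child by a random number of children with mean $1$ cannot decrease the expectation either.
\end{proof}

We also use Theorem 1 of \cite{LS}. It concerns a critical branching random walk on $\Z$ whose offspring distribution has variance $\sigma^2>0$ and finite third moment, and whose steps have mean $0$, variance $\eta^2>0$ and a finite moment of order greater than $4$. It states that the maximal displacement is at least $r$ with probability asymptotic to $6\eta^2/(\sigma^2r^2)$. In that paper particles jump before they reproduce; for the subtree of each child of our initial particle, this changes the maximum by at most one step. Applying the theorem to each coordinate and its negative, we get
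\begin{equation}\label{eq:LS}
 \PP\{M\ge r\}\le C/r^2.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:cond}}

Fix $\gamma\in\mathbb R$, write $\Phi=\Phi(\gamma)$, and set
\begin{gather*}
 U=\sqrt N+\gamma N^{1/4},\qquad T'=U-N^{1/8},\qquad T=U-2N^{1/8},\\
 \alpha_j=\PP\{L=j\},\qquad \alpha_j'=\PP\{L=j,\ M^2\le e^U\},\qquad \varphi(j)=(j-n+\sqrt n)_+.
\end{gather*}
We must show that $\sum_{j\ge n}\alpha_j'\big/\sum_{j\ge n}\alpha_j\to\Phi$. By Theorem~\ref{thm:main}, $\sum_{j\ge n}\alpha_j$ is of order $\sqrt n\,\alpha_n$ and $\sum_j\varphi(j)\alpha_j$ is of order $n\alpha_n$. The terms $j>n+n^{2/3}$ contribute only $o(\alpha_n)$ to the latter sum.

The truncation at $U+1$ does not affect the set $\{t_x\le U\}$. Hence, by Corollary~\ref{cor:partial}, uniformly for $|j-n|\le n^{2/3}$,
\begin{equation}\label{eq:upper}
 \alpha_j'\le\PP_{U+1}\{L=j\}=(\Phi+o(1))\alpha_j,\qquad \PP_T\{L=j\}=(\Phi+o(1))\alpha_j.
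\end{equation}

For a bound in the other direction, note that \eqref{eq:weight} gives $e^{-t-n\lambda(t)}\le Ct^2e^{-2\sqrt N}$ for every large $t$. Note also that $\lambda=\lambda(T)$ and $\lambda'=\lambda(T'+1)$ are of order $n^{-1/2}$. Therefore $\varphi(L)-\varphi(L^\circ)\le C(L-L^\circ)e^{\lambda(L-n)}$, and Lemma~\ref{lem:exit} gives
\begin{equation}\label{eq:err1}
 \EE_T\varphi(L)-\EE_T\varphi(L^\circ)\le CT^6e^{-N^{1/8}}e^{-2\sqrt N}=o(\alpha_n).
\end{equation}
If $M^2>e^U$, then one of the $\mathcal N$ exiting particles has a descendant at distance at least $e^{U/2}/2$ from it. Moreover, $(L^\circ,\mathcal N)$ has the same law under $\PP$ as under $\PP_{T'+1}$, and $\varphi(j)\le CTe^{\lambda'(j-n)}$. So the branching property, \eqref{eq:LS} and Lemma~\ref{lem:exit} give
\begin{equation}\label{eq:err2}
 \EE[\varphi(L^\circ);M^2>e^U]\le Ce^{-U}\,\EE_{T'+1}[\mathcal N\varphi(L^\circ)]\le CT^3e^{-U-n\lambda'}=o(\alpha_n).
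\end{equation}
Using in turn \eqref{eq:err2}, Lemma~\ref{lem:convex}, \eqref{eq:err1} and \eqref{eq:upper}, we obtain
\[
 \sum_j\varphi(j)\alpha_j'\ \ge\ \EE\varphi(L^\circ)-o(\alpha_n)\ \ge\ \EE_T\varphi(L)-o(\alpha_n)\ \ge\ (\Phi-o(1))\sum_j\varphi(j)\alpha_j.
\]
By \eqref{eq:upper} and $\alpha'_j\le\alpha_j$, the positive terms of $\sum_j\varphi(j)(\alpha_j'-\Phi\alpha_j)$ add up to $o(n\alpha_n)$. The last display shows that the negative terms do too. Since $\varphi(j)\ge\sqrt n$ for $j\ge n$, it follows that
\[
 \sum_{j\ge n}|\alpha_j'-\Phi\alpha_j|=o(\sqrt n\,\alpha_n)=o(\PP\{L\ge n\}).
\]
As $\gamma\mapsto\Phi(\gamma)$ is the normal distribution function with mean $0$ and variance $1/2$, this proves the theorem. \qed

\end{document}
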